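\documentclass[prb,aps,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathcal R}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\begin{document}

\title{Localization in a rough billiard: A proof without random phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exact Dirichlet eigenfunctions of a disc with weak Gaussian
roughness. In a part of the Breit--Wigner regime, above the classical chaos
border, we prove that almost all of them are exponentially localized in
angular momentum. The localization length is asymptotically equal to the
classical diffusion constant, $\xi=(1+o(1))D_{cl}$. The proof uses no random
phase hypothesis and no $\sigma$ model. The only randomness is in the shape
of the wall.
\end{abstract}
\maketitle

Quantum interference stops chaotic diffusion on a length fixed by the
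classical diffusion constant. This picture was developed for the kicked
rotator \cite{rotator} and is supported by $\sigma$ model calculations for
the rotator \cite{az} and for random band matrices \cite{fm}. Parts of it
are now theorems. Bourgain proved localization for weak kicks
\cite{bourgain}, and Shi and Wen for the nearest neighbor tangent model at
every coupling \cite{shiwen}. For several band ensembles with independent
entries, the work of Yau and Yin, Drogin, and Yin determines the order of the
localization length, up to small powers of the band width \cite{band}.
These theorems concern lattice models.

The same effect was found numerically in nearly circular billiards
\cite{bcl,fs1}. For a rough disc, Frahm and Shepelyansky \cite{fs1} proposed
that the amplitudes decay in the angular momentum $l$ as $e^{-|l-l_0|/\xi}$,
with
\begin{equation}\label{law}
\xi=D_{cl}=4(k^2-l_0^2)\,\tilde\kappa^2 .
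\end{equation}
Here $k$ is the wave number, the mean radius is $1$, and $\tilde\kappa$ is
the root mean square slope of the wall. Frahm \cite{frahm} derived
(\ref{law}) in three steps. He approximated the reflection at the wall
semiclassically, replaced the Bessel phases by independent random phases, and
expanded the resulting $\sigma$ model in gradients. For a wall with $M$
harmonics he argued that (\ref{law}) extends to the Breit--Wigner regime
$M<D_{cl}<M^2$ (see also Ref.~\cite{fs2}). The errors of these steps are not
controlled. To our knowledge, neither localization nor (\ref{law}) has been
proved for the rough billiard itself.

We prove both for the following ensemble. Let $K\to\infty$ and $M=K^\mu$,
with fixed $1/3<\mu<1/2$. The billiard is $r<1+\rho(\theta)$, where
\begin{equation}\label{wall}
\rho(\theta)=\frac{\sqrt W}{MK}\sum_{2\le|m|\le M\ln^2K}
e^{-|m|/2M}\,\gamma_m\,e^{im\theta},\qquad \gamma_{-m}=\gamma_m^* ,
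\end{equation}
and $\gamma_2,\gamma_3,\dots$ are independent standard complex Gaussians. The
law of large numbers gives $\tilde\kappa^2=(4+o(1))WM/K^2$, so that
$D_{cl}=(1+o(1))D$ with $D(k,l)=16WM(k^2-l^2)/K^2$. We measure the decay at
distance $sD$. The sequences $W$ and $s$ are arbitrary subject to
\begin{equation}\label{scales}
\ln\ln K\ll\ln W\ll s\ll\ln K .
\end{equation}
Thus $M\ll D\ll M^2$. Also $\tilde\kappa\gg M^{-5/2}$, which is the chaos
criterion of Ref.~\cite{fs1}.

Let $u_j$ be a real orthonormal basis of Dirichlet eigenfunctions, with wave
numbers $k_j$. Let $v_j(\theta)$ be the normal derivative of $u_j$ times the
arc length per unit angle. Its Fourier coefficients define the angular
momentum distribution $p_j(l)=|v_{j,l}|^2/\sum_{l'}|v_{j,l'}|^2$, which is
even in $l$. Fix $\epsilon>0$. We call $l>0$ a \emph{peak site} of $u_j$ if,
for both signs and with $D=D(k_j,l)$,
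\begin{equation}\label{peak}
e^{-(2+\epsilon)s}\le\frac1{p_j(l)}\sum_{sD\le\pm(l'-l)\le D\ln^2K}p_j(l')
\le e^{-(2-\epsilon)s}.
\end{equation}
This says that the decay length of the amplitudes is $D$. Our result is the
following.

\emph{With probability tending to one, all but a fraction $o(1)$ of the
eigenfunctions with $K\le k_j\le2K$ have these properties. (i) The peak sites
and their mirror images carry the weight $1-o(1)$ of $p_j$. (ii) If
$\mu\ge0.49$, there is a peak site $l_j$ with $p_j(l_j)=e^{-o(s)}$ such that}
\begin{equation}\label{single}
\sum_{||l|-l_j|\le sD}p_j(l)=1-o(1).
\end{equation}

We first show that neighboring, nearly degenerate levels of the disc are
evenly distributed and are coupled by distinct harmonics. They therefore form
a band matrix with independent entries, whose eigenvectors we analyze next.
We then transfer the result to the exact boundary problem, and finally
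exclude resonances between distant peaks.

We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le B\ln^CK$ with probability
$1-O(K^{-\infty})$, where $O(K^{-\infty})$ is smaller than every power. By
(\ref{scales}), powers of $\ln K$ are $W^{o(1)}$, powers of $W$ are
$e^{o(s)}$, and powers of $e^s$ are $K^{o(1)}$. We take $\epsilon$ small.
The constants in $O(\epsilon s)$ are absolute, so they can be absorbed in
$\epsilon$ at the end. The distance to the nearest integer is
$\|\cdot\|_{\mathbb T}$.

We begin with the levels of the disc, i.e.\ the pairs $(l,k)$ with
$J_l(k)=0$. We keep those with $K+1\le k\le2K-1$ and $c_0\le l/k\le1-c_0$, and
let $c_0\to0$ at the very end. With $\cos\vartheta=l/k$ and
$\pi\Theta(l,k)=k\sin\vartheta-l\vartheta+\pi/4$, Debye's formulas read
\begin{equation}\label{debye}
J_l=\sqrt{\frac2{\pi k\sin\vartheta}}\,[\sin\pi\Theta+O(1/K)],\qquad
J_l'=\sqrt{\frac{2\sin\vartheta}{\pi k}}\,[\cos\pi\Theta+O(1/K)].
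\end{equation}
To count typical levels, choose a real point $(l,k)$ uniformly in a slightly
larger region, and put $\beta=\vartheta/\pi$ and
$\alpha=1/(2\pi k\sin\vartheta)$. Choose $\phi_0$ independently and uniformly
modulo $1$. Let $l_*=\lfloor l\rfloor$, and let $k_*$ be the first wave number
above $k$ with $-\Theta(l_*,k_*)\equiv\phi_0$. Near the levels we kept,
$(l_*,k_*)$ is uniformly distributed up to a factor $1+o(1)$. In the
\emph{window} $|n|\le L=MW\ln^3K$, Taylor's formula and $L^2\ll K$ give
\begin{equation}\label{parabola}
-\Theta(l_*+n,k_*)\equiv\phi_n+O(L/K),\qquad
\phi_n\equiv\phi_0+\beta n-\alpha n^2\in[-\tfrac12,\tfrac12).
\end{equation}
This averaging only counts levels. It is not a hypothesis on the phases.

We use the position $x_l=(l-l_*)/M$ and the energy $E=(k-k_*)/\sigma$, and set
\begin{equation}\label{units}
\sigma=\frac{k_*\sqrt W}{MK},\qquad
\Gamma=M\sigma\sin\vartheta\asymp\sqrt W,\qquad
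d=16\Gamma^2,\qquad \Delta=\Gamma^{1.1},\qquad \delta=K^{0.19(3\mu-1)} .
\end{equation}
Then $D=Md\,[1+O(L/K)]$ in the window. Let $k_*+\sigma\nu_l$ be the zero of
$J_l$ nearest to $k_*$, and $\omega_l=|\nu_l|+\Delta$. The \emph{resonant set}
$\R$ consists of the sites $l=l_*+n$ with $|\phi_n|\le\delta/M$. On $\R$ we
have $\nu_l=\pi M\phi_n/\Gamma+O(ML/K)$, and elsewhere
$|\nu_l|\asymp|\phi_n|/\sigma$. Put $U^0_l=(\Gamma/M)\cot\pi\phi_n$ off $\R$
and $U_l^0=0$ on $\R$.

We claim that the following statements hold with probability $1-o(1)$,
simultaneously for all $x$ intervals $I$ in the window with $|I|\le1$.
\begin{itemize}
\item[(a)] The nonzero differences of sites of $\R$ are all distinct and
exceed $1$ in modulus.
\item[(b)] $\sum_I1/\omega_l\le C\Gamma\ln K$, and at least $W^3$ sites have
$|x_l|\le1$ and $|\nu_l|\le W^3$.
\item[(c)] $|\sum_IU_l^0|\le\Gamma W\delta^{-1/2}$.
\item[(d)] $|\sum_{I\cap\R}(\nu_l-z)^{-1}-i\Gamma|I|\,|\le\Gamma^{0.9}$ for
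$|\Re z|\le2\Delta$ and $\Gamma/4\le\Im z\le4\Gamma$.
\item[(e)] $\|2m\beta\|_{\mathbb T}\ge c_1$ for all but $3c_1M$ integers
$m\in[M,2M]$, where $c_1>0$ is a constant fixed below.
\end{itemize}
The density of $(K\alpha,\beta)$ is bounded. To bound failure probabilities we
may therefore take $\beta$ uniform modulo $1$ and $K\alpha$ independent and
uniform in a fixed positive interval. The $\phi_n$ are then uniform and
pairwise independent. Statement (e) is Weyl's equidistribution theorem. For
(b) we use Chebyshev's inequality: the first bound fails with probability
$O(W^{-1.05})$ on each of the $O(W\ln^3K)$ unit intervals. The $U_l^0$ are
orthogonal, with variance $O(\Gamma^2/M\delta)$, so the Rademacher--Menshov
maximal inequality gives (c).

For (a), the expected number of resonant pairs closer than
$n_0=M\delta^{-2}W^{-2}$ is $O(Ln_0\delta^2/M^2)=o(1)$. A repeated difference
gives resonant indices $n,n+p,n+p',n+p+p'$ with $|p|,|p'|\ge n_0$. It follows
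that $\|2\alpha pp'\|_{\mathbb T}\le4\delta/M$. This is impossible, since
$\delta/M\ll n_0^2/K$ and $L^2/K\ll1$.

Statement (d) needs more than a second moment. For $\Im z\asymp W/M$ we
estimate the sum over $I$ of
\begin{equation}\label{cot}
\cot\pi(\phi_n-z)-i=2i\sum_{h\ge1}e^{2\pi ih(z-\phi_n)} .
\end{equation}
A shift of $n$ preserves the distribution of the phases, so we may assume
$0\le n\le M$. Split the sum over $h$ by a smooth dyadic partition. The terms
$h>(M/W)\ln^2K$ are negligible. The terms $h\lesssim M/W^2$ contribute at most
$MW^{-1+o(1)}$ in $L^2$, including the maximum over $I$. Each remaining piece
has $h\asymp\ell=M/P$ with $W/\ln^2K\lesssim P\lesssim W^2$. It is bounded by
$C\ell(1+\ell\|\phi_n-\Re z\|_{\mathbb T})^{-2}$.

Consider $\ell$ consecutive indices and an arc of length $1/\ell$, at fixed
$\alpha$. Three phases with index differences $0<p<p'$ from the first lie in
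the arc with probability at most $C\gcd(p,p')/(\ell^2p')$. Indeed, the
condition on $p'\beta$ leaves $p'$ intervals of length $2/(\ell p')$. The
condition on $p\beta$ keeps $O(\gcd(p,p'))$ of them, and $\phi_0$ supplies a
factor $1/\ell$. Summing over triples, the number of phases in the arc has
third moment $O(\ln K)$. Hence the sum of the absolute values of our piece
over these $\ell$ indices has $L^3$ norm $O(\ell\ln K)$.

We combine these short sums by the cone decoupling theorem of Bourgain and
Demeter \cite{bd}, in the following form. Suppose that the frequencies of
$F_p$, $0\le p<P$, lie in
$\{t(1,u,u^2):\frac12\le t\le2,\ p\le Pu\le p+1\}$. Then on every ball of
radius $P^2$,
\[
\Big\|\sum_pF_p\Big\|_3\le P^{o(1)}\Big(\sum_p\|F_p\|_3^2\Big)^{1/2},
\]
where the norms on the right carry a weight decaying rapidly off the ball.
Our short sums are of this form in the variables
$\ell(\phi_0,M\beta,-M^2\alpha)$. They are periodic in the first two. The third
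runs over a length $\asymp M^3/(KP)\gg P^2$, because $\mu>1/3$. Summing over
balls, a union of $r$ short sums has $L^3$ norm at most
$W^{o(1)}\ell\sqrt r$. By decomposing $I$ into dyadic unions and two end
pieces, the maximum over $I$ has $L^3$ norm at most
$W^{o(1)}\ell\sqrt P\le MW^{-1/2+o(1)}$.

By subharmonicity these bounds also hold for the supremum over a $z$ disc of
radius $cW/M$. The sum of (\ref{cot}) thus exceeds $MW^{-0.1}$ with
probability at most $W^{-1.2+o(1)}$, and only $W^{1.05+o(1)}$ choices of unit
interval and disc are needed. We rescale $z$ by $\pi M/\Gamma$, remove the
nonresonant terms by (b) and (c), and use $\cot y=1/y+O(y)$ on $\R$. This
proves (d).

We call a level \emph{regular} if it has $|x_l|\le1$ and
$\sigma|\nu_l|\le W/M$ for some window satisfying (a)--(e). The number of
levels in this central cell has second moment $O(W^2)$, by pairwise
independence. By the Cauchy--Schwarz inequality, the windows violating
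(a)--(e) contribute $o(W)$ to its mean. A given level lies in the cell with
probability at least $cW/K^2$. Therefore all but $o(K^2)$ levels are regular.
For each regular level we fix one such window and denote its site by $o$. From
now on probabilities refer to the wall.

We turn to the band matrix on $\R$,
\begin{equation}\label{H}
H_{ll}=\nu_l,\qquad H_{ll'}=-e^{-|x_l-x_{l'}|/2}\,\gamma_{l-l'} .
\end{equation}
By (a), its entries above the diagonal are independent. Let $B$ be the matrix
of multiplication by $-k_*\rho/\sigma$, restricted to the window. On $\R$ it
equals $H-\nu$ up to $O(K^{-\infty})$, and we use the same letter for both. To
get estimates independent of the size of $\R$, we put
\[
\|f\|_\pm=\|\omega^{\pm1/2}f\|,\qquad
\hat B=\omega^{-1/2}B\,\omega^{-1/2},\qquad
\check G=\omega^{1/2}G\,\omega^{1/2}.
\]
A real Gaussian series $\sum g_iA_i$ of $N\times N$ matrices has norm above
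$t$ with probability at most $2Ne^{-t^2/2v}$, where
$v=\max(\|\sum A_iA_i^\dagger\|,\|\sum A_i^\dagger A_i\|)$ \cite{tropp}. Thus
(b) gives
\begin{equation}\label{Bsmall}
\|\hat B\|\prec(\Gamma/\Delta)^{1/2}=\Gamma^{-0.05}.
\end{equation}
The same holds after conjugation by a fixed weight $e^{\chi(x)}$ with
$|\chi'|\le1/8$.

Let $G$ be the resolvent of any principal submatrix of $H$. By (\ref{Bsmall}),
(b) and the min-max principle, this submatrix has at most $W^{2.1}$
eigenvalues in $[-2\Delta,2\Delta]$. Also $\|\check G(i\Delta)\|\le C$. Using
the resolvent identity twice, we get
\begin{equation}\label{wegner}
\|\check G(E)\|\le C(1+\Delta\|G(E)\|),\qquad |E|\le\Delta .
\end{equation}
So for large $X$, the bound $\|\check G(E)\|\le X$ fails only on a set of
energies of measure at most $W^C/X$.

To find the decay rate at a fixed real $E$, $|E|\le\Delta$, we add the sites
one at a time and represent the missing ones by an absorbing self-energy. The
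escaping flux turns out to be almost a martingale. This uses the method of
characteristics \cite{char}, and is guided by the lognormal laws known for
wires and chains \cite{lognormal}. Band matrices with a strong random diagonal
were treated by the $\sigma$ model in Ref.~\cite{strong}. Here we need a proof
for a fixed diagonal.

Label the sites of $\R$ by $n=1,\dots,N$ in increasing order. Let $H_n$ be the
restriction to the first $n$, $q_n=e^{x_{n-1}-x_n}$ (with $q_1=1$), and
$\Lambda_n={\rm diag}(e^{(x_i-x_n)/2})_{i\le n}$. By (d), $q_n=1-o(1)$. For
$\Im z>0$ and a source site $i_0\le n$ define
\[
G_n(z)=(H_n-E-z\Lambda_n^2)^{-1},\qquad
t_n(z)=\Tr\Lambda_nG_n\Lambda_n,\qquad F_n(z)=(G_n)_{i_0i_0}.
\]
Both $t_n$ and $F_n$ have positive imaginary part. Put $G=G_{n-1}(qz)$,
$\Lambda=\Lambda_{n-1}$, $q=q_n$, $Z=\Lambda G\Lambda$, $u=\Lambda Ge_{i_0}$
and $\tilde u=\Lambda G^\dagger e_{i_0}$. If $\gamma$ is the new column of
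standard Gaussians, Schur's formula gives
\begin{align}
g&=(\nu_n-E-z-q\gamma^\dagger Z\gamma)^{-1},\nonumber\\
t_n(z)&=q\,t_{n-1}(qz)+g\,(1+q^2\gamma^\dagger Z^2\gamma),\label{rec}\\
F_n(z)&=F_{n-1}(qz)+qg\,\Pi,\qquad
\Pi=(\tilde u^\dagger\gamma)(\gamma^\dagger u).\nonumber
\end{align}
At the argument $qz$, with $\langle\cdot\rangle$ the average over $\gamma$, we
have
\begin{equation}\label{ward}
\Tr Z^2=t',\quad \langle\Pi\rangle=F',\quad 2\tilde u^\dagger Zu=F'',\quad
\|Z\|_{HS}^2=\frac{\Im t}{\Im qz},\quad
\|u\|^2=\|\tilde u\|^2=\frac{\Im F}{\Im qz}.
\end{equation}

We evaluate (\ref{rec}) at $z=b_n$, where
\begin{equation}\label{dyson}
m_n=\frac1{\nu_n-E-\Sigma_n},\quad \Sigma_n=b_n+q_na_{n-1},\quad
a_n=q_na_{n-1}+m_n,\quad b_{n-1}=q_n(b_n+m_n),
\end{equation}
with $a_0=0$ and $b_N=i\Gamma$. To solve (\ref{dyson}), consider the convex set
of sequences with $|\Sigma_n-i\Gamma(2-e^{x_1-x_n})|\le\Gamma/2$ and with
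variation at most $\Gamma\ln^2K$ per unit length. On this set, (b) and the
imaginary part of (d) give $\sum_I|m_n|\le C\Gamma\ln K$. Summation by parts in
(d), with Cauchy's estimate for the $z$ derivatives, gives
$\sum_Im_n-i\Gamma|I|\prec\Gamma^{0.9}$ and $\sum_Im_n^2\prec\Gamma^{-0.1}$.
Hence the map $\Sigma\to m\to\Sigma$ preserves the set, and Brouwer's theorem
gives a solution. It has $b_n=i\Gamma(1+o(1))$ and $a_n=O(\Gamma)$. Since
$|m_n|^2=\Im m_n/\Im\Sigma_n$,
\begin{equation}\label{half}
\sum_I|m_n|^2=|I|/2+o(1)+O(e^{-{\rm dist}(I,x_1)}).
\end{equation}

Put $\tau_n=t_n(b_n)-a_n$, $Y_n=\Im F_n(b_n)$ and
$\kappa_n=\Gamma F_n'(b_n)/Y_n$. We stop the process when $|\tau_n|$ first
exceeds $1$. Until then, Harnack's inequality gives
$|t^{(p)}|\le C\Gamma^{1-p}$ and $|F^{(p)}|\le CY\Gamma^{-p}$ near $i\Gamma$,
for $p=1,2,3$. Also $\|Z\|_{HS}\le C$ and $\|Z\|,|g|\le C/\Gamma$. We use the
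Gaussian estimate $\gamma^\dagger A\gamma-\Tr A\prec\|A\|_{HS}$ and its moment
version. With $m=m_n$ and $\zeta=q(\gamma^\dagger Z\gamma-a_{n-1})$,
\begin{equation}\label{gexp}
g=m+m^2\zeta+m^3\zeta^2+m^3g\zeta^3,\qquad \zeta\prec1,\qquad
\langle\zeta\rangle=q\tau_{n-1}+O(|m|).
\end{equation}
Insert this in (\ref{rec}) and in its $z$ derivative, and expand using
$b_{n-1}=qb_n+qm$. The mean terms linear in $m$ cancel. We find that
$y_n=Y_n/Y_{n-1}-1$ is a centered term of size $O_\prec(|m|/\Gamma)$ plus
$O_\prec(|m|^2/\Gamma)$. Moreover, $X=\tau$ and $X=\kappa$ both obey
\begin{equation}\label{X}
X_n=\lambda_nX_{n-1}+\mathcal M_n+O_\prec(|m|^2/\Gamma),\qquad
\lambda_n=q\,[1+m^2(1+q^2T_n)].
\end{equation}
Here $T_n=\Tr Z^2=O(1)$, and $\mathcal M_n$ is a centered quadratic form in
$\gamma$ of size $O_\prec(|m|/\Gamma)$.

The derivative of the second line of (\ref{rec}) gives
$T_{n+1}-T_n\prec1-q_n+(|m_n|+|m_{n+1}|)/\Gamma$. So $T_n$ has variation
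$O_\prec(1)$ per unit length, and summation by parts yields
$\sum_Im_n^2(1+q_n^2T_n)=o(1)$. The product of the $\lambda_n$ over a length
$x$ is therefore $O(e^{-x/2})$, while $\sum_I|\lambda_n-1|\le C$. By
Burkholder's inequality and (\ref{half}), the partial sums over $I$ of the last
two terms in (\ref{X}) are $O_\prec(1/\Gamma)$. Solving (\ref{X}) by summation
by parts, with $\tau_0=0$ and $|\kappa_{i_0}|\le C$, we obtain
\begin{equation}\label{small}
\tau_n\prec1/\Gamma,\qquad \kappa_n\prec1/\Gamma+e^{-(x_n-x_{i_0})/2}.
\end{equation}
In particular, the process is stopped only with probability $O(K^{-\infty})$.

We can now compute the first two moments of $y_n$. With derivatives taken at
$qb_n$, the increment of $F$ is
$qg\Pi-qmF'-\frac12q^2m^2F''+O(|m|^3Y/\Gamma^3)$. Wick's theorem gives
\[
\langle\zeta\Pi\rangle=\langle\zeta\rangle F'+\tfrac12qF'',\quad
\langle\zeta^2\Pi\rangle=\langle\zeta^2\rangle F'+O(Y/\Gamma^2),\quad
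\langle|\Pi-F'|^2\rangle=\|u\|^4,\quad \langle(\Pi-F')^2\rangle=F'^2 .
\]
The terms with $F''$ cancel in the mean, and (\ref{ward}), (\ref{gexp}) and
(\ref{small}) yield
\begin{equation}\label{moments}
\langle y_n\rangle\prec\frac{|m|^2}{\Gamma^2}\Big(|\kappa_{n-1}|
+\frac1\Gamma\Big),\qquad
\langle y_n^2\rangle=\frac{|m|^2}{2\Gamma^2}\,[1+o(1)+O(|\kappa_{n-1}|^2)].
\end{equation}
Throughout the window, the partial sums of $\langle y_n\rangle$, of $|y_n|^3$
and of the martingale differences $y_n^2-\langle y_n^2\rangle$ are $o(1)$.
Thus $\ln Y_n$ is, up to $o(1)$, a martingale minus half its conditional
variance. By (\ref{half}), this variance grows at the rate $(1+o(1))/4\Gamma^2$,
which is $4+o(1)$ per length $d$. The increments are $O_\prec(\Gamma^{-2})$.
After truncating them, the martingale Bernstein inequality \cite{freedman}
gives
\begin{equation}\label{LD}
{\rm Prob}\big(|\ln(Y_n/Y_{i_0})+2r|>\epsilon r\big)\le
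Ce^{-cr}+O(K^{-\infty}),\qquad r=(x_n-x_{i_0})/d\ge1 .
\end{equation}
Since $Md\simeq D$, this is the origin of the constant in (\ref{law}). Note
that $Y_{i_0}=\Im g\le1$, and that $Y_{i_0}\ge c\Gamma|g|^2\ge W^{-C}$ if
$|\nu_{i_0}|\le W^3$.

We next remove the absorber. Let $G=(H-E)^{-1}$ and $f=Ge_{i_0}$. Denote by
$<$ and $>$ the sites up to $n$ and beyond $n$, and put $G_<=G_n(0)$ and
$y=\|\Lambda_nG_<e_{i_0}\|$. The resolvent identity and (\ref{ward}) give
\[
c\sqrt{Y_n/\Gamma}\le y\le C(1+\Gamma\|G_<\|)\sqrt{Y_n/\Gamma}.
\]
Given $H_n$, the vector $h=B_{><}G_<e_{i_0}$ has independent Gaussian entries
of variance $y^2e^{x_n-x_i}$. By (b) and (d), $\|h\|_-\le W^Cy$, and
$\|h\|_-\ge y$ if the cut is at distance at least $2$ from the right end. Both
hold with probability $1-O(K^{-\infty})$. Schur's formula gives
$f_>=-G_{>>}h$ and $h=-(H_>-E-B_{><}G_<B_{<>})f_>$. Hence
\begin{equation}\label{compare}
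c\,\|h\|_-/(1+\|\check G_<\|)\le\|f_>\|_+\le\|\check G\|\,\|h\|_- .
\end{equation}
Trivially $\|f_>\|\le\|f_>\|_+$. For a converse, multiply
$(\nu-i\Delta)f=e_{i_0}-Bf+(E-i\Delta)f$ by $\min(1,e^{(x-x_n)/8})$ and use
(\ref{Bsmall}). For $x_n-x_{i_0}\ge d$ this gives
\[
\|f_>\|_+\le C\sqrt\Delta\,\big[\|1_{x\ge x_n-d}f\|+e^{-d/8}(1+\|f\|)\big].
\]
The same arguments apply with the order of the sites reversed.

We say that a vector $f$ has \emph{correct tails}, and that a matrix $A$ is
\emph{local}, if respectively
\begin{equation}\label{tails}
\|1_{\pm x\ge rd}f\|=e^{-s+O(\epsilon s)}\ \ (|r-s|\le1),\qquad
|A_{ll'}|\le K^Ce^{-|x_l-x_{l'}|/2d}.
\end{equation}
We have shown the following. Outside a set of $E\in[-\Delta,\Delta]$ of mean
measure at most $e^{-cs}$, we have $\|\check G\|\le e^{\epsilon s}$, the matrix
$G$ is local, and $Ge_l$ has correct tails whenever $|x_l|\le1$ and
$|\nu_l|\le W^3$. For the tails, use (\ref{LD}) and (\ref{compare}), with
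$X=e^{\epsilon s}$ in the estimate after (\ref{wegner}). For locality, use
$X=K^3$ for all cuts and (\ref{LD}) for all pairs with $r\ge C\ln K$. Deleting
one site changes (d) by $O(1/\Gamma)$, so the conclusion also holds for the
resolvent $G^{(o)}$ of $H$ with the site $o$ deleted.

We now pass to the normalized eigenvectors $H\psi=E_0\psi$. We call $\psi$
\emph{good} if $|E_0|\le\Delta$, $|\psi_o|\ge W^{-2}$, $\psi$ has correct
tails, and $G^{(o)}(E_0)$ is local with $\|\check G^{(o)}\|\le e^{\epsilon s}$.
We claim that with probability $1-o(1)$,
\begin{equation}\label{good}
\sum_{\psi\ {\rm good}}|\psi_o|^2=1-o(1).
\end{equation}
By (\ref{Bsmall}) and $\nu_o=O(\Gamma)$, we have
$\Delta\Im G_{oo}(i\Delta)=1-o(1)$. So the eigenvalues outside
$[-\Delta,\Delta]$ carry weight $o(1)$. Those inside with $|\psi_o|<W^{-2}$
carry at most $W^{2.1-4}$. The diagonal is not random, so for the others we
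must move $E_0$ with an off-diagonal entry.

Let $\mathcal C$ be the set of sites $l\ne o$ with $|x_l|\le1$ and
$|\nu_l|\le W^3$. By (b), $W^3-1\le|\mathcal C|\le W^C$. Delete $\mathcal C$
from $H$, and let $\mathcal V$ be the spectral subspace of the rest for
$[-2\Delta,2\Delta]$. Decompose
$\psi=\psi_{\mathcal C}+\psi_{\mathcal V}+\psi_\perp$. The eigenvalue equation
off $\mathcal C$ and the proof of (\ref{wegner}) give
$\|\psi_\perp\|_+\le C\|\psi_{\mathcal C}\|_+$. The equation on $\mathcal C$
then gives $\|1_{\mathcal C}B\psi_{\mathcal V}\|\le W^C\|\psi_{\mathcal C}\|$.
The rows coupling $\mathcal C$ to the rest are independent of each other and
of $\mathcal V$. Their entries have variances $\asymp e^{-|x|}$, and
$|\mathcal C|\gg\dim\mathcal V$. Gaussian concentration and a net argument thus
give $\|1_{\mathcal C}Bf\|\ge|f_o|$ for all $f\in\mathcal V$, with probability
$1-o(1)$. So each remaining eigenvector has $|\psi_l|\ge W^{-C}$ for some
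$l\in\mathcal C$. It follows that $|\partial E_0/\partial t|\ge W^{-C}$, where
$t$ is the real or the imaginary part of $H_{lo}$. Call the other part $t'$.

Fix $l$ and this choice of $t$. Off the site $o$, the vector $\psi/\psi_o$
equals $f(E_0)$, where $f(E)=-G^{(o)}(E)Be_o$. This vector is affine in
$H_{lo}$, with slope $-G^{(o)}e_l$. Let $\mathcal B$ be the set of
$E\in[-\Delta,\Delta]$ at which $G^{(o)}$ violates its two bounds, or $f(E)$
fails to have correct tails for some $|t|\le\ln K$. This set does not depend
on $t$.

Its mean measure is at most $e^{-cs}$. The upper bound on the tails follows
from those for $Ge_o=G_{oo}\,(1,f)$ and $G^{(o)}e_l$, since
$|G_{oo}|^{-1}\le e^{2\epsilon s}$. For the lower bound, complete the square:
\[
\|1_{\pm x\ge(s+1)d}f\|\ge|t'-t_\pm|\;\|1_{\pm x\ge(s+1)d}G^{(o)}e_l\|.
\]
Here $t_\pm$ is independent of $t$ and $t'$, so $|t'-t_\pm|<e^{-\epsilon s}$
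has probability $O(e^{-\epsilon s})$.

Finally, $\det(H-E)$ is quadratic in $t$. As $t$ varies, almost every $E$ is
therefore attained at most twice by the eigenvalues. We change variables from
$t$ to $E_0$. The probability that an eigenvalue with
$|\partial_tE_0|\ge W^{-C}$ lies in $\mathcal B$ is then at most $W^Ce^{-cs}$.
Summing over $l$ and the two choices of $t$ proves (\ref{good}).

We come to the exact billiard. Green's identity for an eigenfunction and
$J_l(kr)e^{-il\theta}$ gives the null field equations \cite{waterman}
\begin{equation}\label{null}
\int_0^{2\pi}\frac{d\theta}{2\pi}\,J_l(k+k\rho)\,e^{-il\theta}\,v(\theta)=0
\qquad\text{for all } l .
\end{equation}
With probability $1-O(K^{-\infty})$, all $\gamma_m$ in (\ref{wall}) are bounded
by $\ln K$, and $K|\rho|\le\varrho=(W/M)^{1/2}\ln K$. Let $l$ be in the window
and $E$ be complex with $|E|\le2\Delta$. Bessel's equation gives
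\[
J_l(k+y)=J_l(k)\,[1+O(y^2)]+J_l'(k)\,[y+O(y^2/K)+O(y^3)],
\]
where the brackets are power series with uniformly bounded coefficients.
Restricted to the window, the matrix of (\ref{null}) is thus
$J\mathsf C+J'\mathsf S$, with $J$ and $J'$ diagonal and, in operator norm,
\[
\mathsf C=1+O(\varrho^2),\qquad
\tilde B:=-\mathsf S\mathsf C^{-1}/\sigma=B+O(\varrho^3/\sigma).
\]
We write $O(\eta)$ for any quantity bounded by $\delta^{-1/2}K^{o(1)}$. In
particular $\varrho^3/\sigma=M^{-1/2}K^{o(1)}=O(\eta)$.

Put $w=\mathsf Cv$. Multiply the resonant rows by $-1/(\sigma J_l')$ and the
others by $\omega_l/J_l$. All these factors have modulus
$\asymp\sqrt K/\sigma$. The rows become
\begin{equation}\label{T}
(\mathsf Tw)_l=V_lw_l+(\tilde Bw)_l\ \ (l\in\R),\qquad
(\mathsf Tw)_l=\omega_l\,[w_l+U_l(\tilde Bw)_l]\ \ (l\notin\R).
\end{equation}
Here $V_l=-J_l/(\sigma J_l')=\nu_l-E+O(\sigma\delta^2)$ on $\R$. Off $\R$,
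Eqs.~(\ref{debye}) and (\ref{parabola}) and the Riccati equation for
$J_l'/J_l$ give $U_l=-\sigma J_l'/J_l=U_l^0+O(\Delta/\nu_l^2)$. We set $U=0$ on
$\R$, so that $|U_l|\le C/\omega_l$ everywhere. By (\ref{Bsmall}) the
nonresonant components can be eliminated. This leaves on $\R$ the matrix
\begin{equation}\label{schur}
V+\tilde B-(1+\tilde BU)^{-1}\tilde BU\tilde B .
\end{equation}

In an entry of $BU^0B$, each product of two $\gamma$'s occurs at most twice.
The variance of the entry is therefore at most
$C\sum|U_l^0|^2\le W^C/\delta$. Its mean vanishes off the diagonal. On the
diagonal the mean is $O(\eta)$, by (c) and summation by parts. Since
$\sum1/\omega_l\le W^C$, Markov's inequality gives
\begin{equation}\label{BUB}
\|\omega^{-1/2}BU^0B\,\omega^{-1/2}\|_{HS}=O(\eta)
\end{equation}
with probability $1-o(1)$. Also $\omega(U-U^0)=O(\Delta\Gamma/\delta)$. So
(\ref{schur}) equals $H-E$ up to an error of norm $O(\eta)$ from $\|\cdot\|_+$
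to $\|\cdot\|_-$. The eliminated components have ordinary norm
$O(\eta)\|w_\R\|_+$.

These estimates survive the exponential weights needed to isolate the window.
Let $A$ be local, and let $\chi(x)$ have Lipschitz constant $1/(d\ln K)$. Then
$\|e^{z\chi}Ae^{-z\chi}\|\le K^C$ for $\Re z=\frac12\ln K$, and the three lines
theorem gives
\begin{equation}\label{three}
\|e^\chi Ae^{-\chi}\|\le C(\|A\|+1/K).
\end{equation}
The power $(k\rho)^p$ has range $pM\ln^2K$ and norm at most $(C\varrho)^p$. So
$\mathsf C^{\pm1}$, $\tilde B$ and $\tilde BU\tilde B$ are local.

Fix a good $\psi$, and let $|E-E_0|\le e^{-s}$. By a Neumann series around
$G^{(o)}(E_0)$, the matrix $\mathsf T$ without its row and column $o$ has an
inverse of norm $K^{o(1)}$ from $\|\cdot\|_-$ to $\|\cdot\|_+$. By
(\ref{three}), this remains true with the weights $e^\chi$. Let $\varphi(E)$
solve the rows $l\ne o$ of $\mathsf T\varphi=0$ with $\varphi_o=1$, and put
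$\mathfrak g(E)=(\mathsf T\varphi)_o$. Both are analytic, and
\begin{align}
\|\varphi-\psi/\psi_o\|&=O(\eta)+O(K^{o(1)}|E-E_0|),\nonumber\\
\mathfrak g&=1/G_{oo}(E)+O(\eta)
=(1+o(1))\,(E_0-E)/|\psi_o|^2+O(\eta).\label{g}
\end{align}
By Rouch\'e's theorem, $\mathfrak g$ has exactly one zero $E^*=E_0+O(\eta)$,
and $|\mathfrak g|\ge|E-E^*|/2$ near it.

The components of $v$ outside the window act as a source in (\ref{T}). This
source is at most $K^C\|v\|$ and decays exponentially, on the scale $M\ln^2K$,
from the two ends. Take $\chi$ proportional to the distance from the ends. Its
effect in the inner half of the window is then $O(K^{-\infty})\|v\|$. Now let
$u_j$ be an eigenfunction with $|E_j-E_0|\le\delta^{-1/8}$ and
$p_j(o)\ge K^{-3}$. We call such a pair $(j,o)$ \emph{certified}. In the inner
half, $w=w_o\varphi$ and $w_o\mathfrak g=0$ up to $O(K^{-\infty})\|v\|$. Hence
\begin{equation}\label{cert}
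E_j=E^*+O(K^{-\infty}),\qquad v_j/v_{j,o}=\psi/\psi_o+O(\eta),
\end{equation}
the second in $\ell^2$ of the inner half. Now $\psi$ has correct tails, and by
locality it is $O(K^{-\infty})$ beyond $|x|=\frac12d\ln^2K$. Since
$O(\eta)\ll e^{-2s}$, the site $o$ is a peak site of $u_j$.

It remains to see that certified pairs carry almost all the weight. For
$E=E_0+iy$ with $y=\delta^{-1/4}$ or $y=\delta^{-1/8}$, let $u$ solve the
Helmholtz equation with boundary values $e^{io\theta}$. Define $v$ from its
normal derivative as before. The resolvent bound and Rellich's identity give
$\|v\|\le K^C$. Green's identity now gives (\ref{null}) with a right-hand side
equal to $kJ_o'(k)[e_o+O(\varrho)]$ in the window. That is,
$\mathsf Tw=-(k/\sigma)[e_o+O(\varrho)]$ apart from the source at the ends, and
so $v_o=-(1+o(1))\,k/(\sigma\mathfrak g)$.

Green's identity also gives $-2\pi\Im v_o=\Im(k^2)\|u\|^2$ and
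$|(k^2-k_j^2)(u_j,u)|=2\pi|v_{j,o}|$. Rellich's identity gives
$\sum_l|v_{j,l}|^2=(1+o(1))k_j^2/\pi$, uniformly in $j$. With Parseval's
identity and (\ref{g}) we obtain
\begin{equation}\label{sumrule}
\sum_jp_j(o)\,\frac{y^2}{(E_j-E_0)^2+y^2}\,\frac{4k_j^2}{|k+k_j|^2}
=(1+o(1))\,|\psi_o|^2 .
\end{equation}
For the smaller $y$, the terms with $|E_j-E_0|>\delta^{-1/8}$ contribute at
most $C\delta^{-1/4}$ times the sum for the larger $y$. Of the other terms,
those with $p_j(o)<K^{-3}$ contribute $O(1/K)$. So the pairs certified by
$\psi$ have weight at least $(1-o(1))|\psi_o|^2$. Different good eigenvalues
are at least $e^{-s}$ apart, because $1/G_{oo}$ has only one zero in each disc.
By (\ref{good}), each regular level therefore supplies certified weight
$1-o(1)$, with probability $1-o(1)$.

The billiard lies between the discs of radii $1\pm\varrho/K$, so it has
$(\frac34+o(1))K^2$ eigenfunctions with $K\le k_j\le2K$. Each has weight at
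most $\frac12$ on $l>0$. As $c_0\to0$, the number of regular levels is
$(\frac38+o(1))K^2$. The mean uncertified weight is therefore $o(K^2)$, and
Markov's inequality proves (i).

For (ii) we must rule out that one eigenfunction has two distant peaks. By
(\ref{cert}), this would force the wave numbers $k_*+\sigma E^*$ of two windows
to agree within $O(K^{-\infty})$. The two windows depend on the same
$\gamma_m$, so independence is not available. Instead we show that a suitable
harmonic shifts the two wave numbers differently in second order.

Let $\mu\ge0.49$. Take two regular levels whose wave numbers differ by at most
$1$ and whose sites differ by at least $C_1sMW$, with $C_1$ large. Their windows
have slopes $\beta$ and $\beta'$, and
$b=\min(1,M|\beta-\beta'|)\ge cC_1sWM^2/K$. For $M\le m\le2M$ consider
\[
\sin^2\pi m\beta-\sin^2\pi m\beta'
=\sin\pi m(\beta-\beta')\,\sin\pi m(\beta+\beta').
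\]
This is $O(b)$. Its mean square over $m$ is at least $cb^2$, because $2\beta$,
$2\beta'$ and $\beta+\beta'$ stay away from the integers. So its modulus
exceeds $cb$ for a fraction $c_2(c_0)>0$ of these $m$. With $c_1=c_2/10$ in
(e), we can fix one such $m$ with
$\|2m\beta\|_{\mathbb T},\|2m\beta'\|_{\mathbb T}\ge c_1$.

In either window, call a site \emph{far} if $\omega_l\ge c/\sigma$. By
(\ref{parabola}), at most one of $l$, $l+m$, $l+2m$ is not far. In particular
$H$ and its good eigenvectors do not depend on $\gamma_m$. Start from a wall
satisfying the bounds used above in both windows. Replace $\gamma_{\pm m}$ by
$\gamma_{\pm m}+t$, with complex $|t|\le t_0$ and $\sigma t_0^2=K^{-0.001}$.
Then $K\rho$ is still $O(\varrho)$, and $B$ becomes $B+tQ$, where
$Q_{l,l\pm m}=-e^{-m/2M}$. We have $\|t\hat Q\|\le Ct_0\sqrt\sigma=o(1)$.

We evaluate the new terms in (\ref{schur}). Since $l$ or $l\pm m$ is far,
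$\sum_l|U_{l\pm m}|^2/\omega_l\le K^{o(1)}\sigma/\delta$. So $tQUB$ and $tBUQ$
are $O(\eta)$ in the norm of (\ref{BUB}). For the same reason, the entries of
$t^2\omega^{-1/2}QUQ\,\omega^{-1/2}$ are $O(\eta)$, except for the diagonal
entries on $\R$. The factor $(1+\tilde BU)^{-1}$ acts as the identity on
vectors supported in $\R$. Therefore (\ref{schur}) becomes $H-\Phi-E+O(\eta)$,
with the potential
\begin{equation}\label{Phi}
\Phi_l=t^2e^{-m/M}(U_{l+m}+U_{l-m})
=t^2e^{-m/M}\,\frac{\sigma m^2}{k_*}
\Big[\frac1{\sin^2\pi m\beta}+O\big((1+|x_l|)M^2/K\big)\Big].
\end{equation}
For the second equality we expanded the two cotangents, using
$\phi_{n\pm m}\equiv\pm m(\beta-2\alpha n)+\phi_n-\alpha m^2$. Within $2M$
sites of the ends a term may be missing. There $\Phi=O(\sigma t_0^2)$ and
$f(E)=O(K^{-\infty})$, so these sites have no effect.

The Neumann series leading to (\ref{g}) still converges. The zero $E^*(t)$ is
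thus analytic for $|t|\le t_0$, and expanding to first order in $\Phi$ gives
\[
E^*(t)=E_0-\sum_l|\psi_l|^2\Phi_l+O(\eta)
+O\big(K^{-0.002+o(1)}(M^2/K)^2\big).
\]
Here $\sum|\psi_l|^2|x_l|\le Csd$ by (\ref{tails}). Hence the difference of the
two wave numbers is a constant plus $At^2$ plus a remainder, with $A$ real and
\[
|A|\,t_0^2\ge c\,\sigma K^{-0.001}\,b\,M^2/K .
\]
For $\mu\ge0.49$ we have $M^2/K\ge K^{-0.02}$ and $O(\eta)\le K^{-0.044}$. So
for large $C_1$ the remainder is at most $|A|t_0^2/100$. By Cauchy's estimate,
the second derivative of the difference is within $|A|$ of $2A$ for
$|t|\le t_0/2$. Since $|A|\ge K^{-2}$, the real $t$ in this range for which the
difference is below $K^{-20}$ have measure $O(K^{-9})$. The range includes all
values of $\Re\gamma_m$ with $|\gamma_m|\le\ln K$. Conditioning on the other
variables, a coincidence has probability $O(K^{-9})$. There are only
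$K^{4+o(1)}$ pairs of levels and good eigenvectors.

With probability $1-o(1)$, any two certified sites of the same eigenfunction
are thus within $C_1sMW$ of each other. They are then within $sD$, since
otherwise (\ref{cert}) would give each of them less weight than the other.
Together with the weight count for (i), this proves (\ref{single}) for any
certified site $l_j$. Equation (\ref{cert}) then gives
$p_j(l_j)\ge W^{-4}/3$, which completes the proof of (ii).

The condition $\mu>1/3$ entered through (a) and (d). It makes the curvature of
the Bessel phase strong enough to replace random phases, and it has the same
exponent as the classical chaos border $M^3\sqrt W\sim K$. The other
restrictions come from the method. We used $\mu<1/2$ for the parabola
(\ref{parabola}) and for (a), and the exponential weights in (\ref{wall}) to
close the recursion (\ref{rec}). We used $W=K^{o(1)}$ and $s\ll\ln K$ to keep
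the tails above the error $O(\eta)$. We make no claim for other weights of the
harmonics, or for the regime $k|\rho|\gg1$, which Ref.~\cite{frahm} also
treats. For $1/3<\mu<0.49$ we determine the decay of the peaks but not their
number.

To summarize, we have proved the law $\xi=D_{cl}$, with its constant and its
dependence on angular momentum, for the exact eigenfunctions of a rough disc
in a regime where $D_{cl}/M\to\infty$. For $0.49\le\mu<1/2$, almost every
eigenfunction is concentrated near a single value of $|l|$, on a fraction
$K^{\mu-1+o(1)}$ of the classically allowed range. These eigenfunctions are
therefore not ergodic, although the roughness lies far above the chaos border.
Extending the proof to walls whose height exceeds the wavelength remains open.

\begin{thebibliography}{99}
\bibitem{rotator} S. Fishman, D. R. Grempel, and R. E. Prange, Phys. Rev.
Lett. {\bf 49}, 509 (1982); D. L. Shepelyansky, {\it ibid.} {\bf 56}, 677
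(1986).
\bibitem{az} A. Altland and M. R. Zirnbauer, Phys. Rev. Lett. {\bf 77}, 4536
(1996).
\bibitem{fm} Y. V. Fyodorov and A. D. Mirlin, Phys. Rev. Lett. {\bf 67}, 2405
(1991).
\bibitem{bourgain} J. Bourgain, Ann. of Math. {\bf 156}, 249 (2002).
\bibitem{shiwen} Y. Shi and L. Wen, arXiv:2611.18320.
\bibitem{band} H.-T. Yau and J. Yin, arXiv:2501.01718; R. Drogin,
arXiv:2508.05802; J. Yin, arXiv:2611.09776.
\bibitem{bcl} F. Borgonovi, G. Casati, and B. Li, Phys. Rev. Lett. {\bf 77},
4744 (1996).
\bibitem{fs1} K. M. Frahm and D. L. Shepelyansky, Phys. Rev. Lett. {\bf 78},
1440 (1997).
\bibitem{frahm} K. M. Frahm, {\it Localization in a rough billiard: A $\sigma$
model formulation}, Phys. Rev. B {\bf 55}, R8626 (1997).
\bibitem{fs2} K. M. Frahm and D. L. Shepelyansky, Phys. Rev. Lett. {\bf 79},
1833 (1997). The picture of an effective band matrix with a strong diagonal is
due to this work and Ref.~\cite{frahm}.
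\bibitem{bd} J. Bourgain and C. Demeter, Ann. of Math. {\bf 182}, 351 (2015),
Theorem 1.2, used with $p=3$ in its standard local form.
\bibitem{tropp} J. A. Tropp, Found. Comput. Math. {\bf 12}, 389 (2012).
\bibitem{char} See, e.g., P. von Soosten and S. Warzel, Electron. J. Probab.
{\bf 24}, no.~75 (2019).
\bibitem{lognormal} A. D. Mirlin, Phys. Rep. {\bf 326}, 259 (2000);
B. Rifkind and B. Vir\'ag, Geom. Funct. Anal. {\bf 28}, 1394 (2018).
\bibitem{strong} Y. V. Fyodorov and A. D. Mirlin, Phys. Rev. B {\bf 52},
R11580 (1995); K. Frahm and A. M\"uller-Groeling, Europhys. Lett. {\bf 32},
385 (1995).
\bibitem{freedman} D. A. Freedman, Ann. Probab. {\bf 3}, 100 (1975). A
martingale with increments bounded by $1$ and total conditional variance at
most $v$ deviates by more than $t$ with probability at most
$2e^{-t^2/2(v+t)}$.
\bibitem{waterman} P. C. Waterman, J. Acoust. Soc. Am. {\bf 45}, 1417 (1969).
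\end{thebibliography}
\end{document}
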